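\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathfrak X}
\newcommand{\A}{\mathcal A}
\newcommand{\divo}{\operatorname{div}_H}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\mo}{\operatorname{mo}}
\newcommand{\tl}[1]{[\![#1]\!]}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Calder\'on--Zygmund estimates in Carnot groups]
{Second order Calder\'on--Zygmund estimates for the $p$-Laplace equation
in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a Carnot group of any step, and for $p>3/2$, the horizontal
derivatives of the stress $|\X u|^{p-2}\X u$ are square integrable as soon as
the $p$-Laplacian of $u$ is. The bound $3/2$ is sharp. In groups of rank two we
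determine all $q\ge2$ for which the corresponding $L^q$ estimate holds.
\end{abstract}

\maketitle

\section{Introduction}

Let $\G$ be a Carnot group of step $s\ge 2$, rank $k$ and homogeneous dimension
$Q$, and let $\X u=(X_1u,\dots,X_ku)$ be the horizontal gradient of a function
$u$. This paper concerns the equation
\begin{equation}\label{eq}
\divo\big(|\X u|^{p-2}\X u\big)=f,\qquad 1<p<\infty,
\end{equation}
which is the Euler--Lagrange equation of $\int(\frac1p|\X u|^p+fu)\,dx$. Its
solutions with $f=0$ are the $p$-harmonic functions. We write
\[
\A(z)=|z|^{p-2}z,\qquad \sigma=\A(\X u),\qquad
\|g\|_{t,B}=\Big(\frac1{|B|}\int_B|g|^t\,dx\Big)^{1/t},
\]
and call $\sigma$ the stress. Equation \eqref{eq} prescribes the trace of the
matrix $\X\sigma$. The basic question of second order regularity is whether the
trace controls the whole matrix, that is, whether
\begin{equation}\label{CZ}
\|\X\sigma\|_{q,B_r}\le c\big(\|f\|_{q,B_{2r}}+r^{-1}\|\sigma\|_{1,B_{2r}}\big).
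\end{equation}
We say that \eqref{CZ} \emph{holds} if every weak solution
$u\in HW^{1,p}(B_{2r})$ with $f\in L^q(B_{2r})$ has $\sigma\in HW^{1,q}(B_r)$
and satisfies \eqref{CZ} with $c=c(\G,p,q)$. The definitions are recalled in
Section \ref{s:pre}.

For $p=2$, estimate \eqref{CZ} is Folland's theorem \cite{Fo}. In Euclidean
space, Cianchi and Maz'ya \cite{CiM} proved it for $q=2$ and all $p>1$. See
\cite{AKM} for measure data, and the recent papers of De Filippis, Kuusi and
Mingione \cite{DKM1,DKM2} for a Euclidean theory with other exponents $q$.

In Carnot groups, the nonlinear theory has concentrated on first derivatives.
The following theorem is due to Zhong \cite{Zh} and Mukherjee and Zhong
\cite{MZ} in the Heisenberg group $\mathbb H^n$, and to Citti and Mukherjee
\cite{CM} in step two.

\begin{theorem}\label{t:known}
Let $s=2$, $1<p<\infty$, $\e\ge0$, and let $h\in HW^{1,p}(B_{2r})$ be a weak
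solution of $\divo\big((\e+|\X h|^2)^{\frac{p-2}2}\X h\big)=0$. Then
\[
\sup_{B_r}|\X h|+r^{\alpha}[\X h]_{C^{\alpha}(B_r)}
\le c\,\big\|(\e+|\X h|^2)^{1/2}\big\|_{p,B_{2r}},
\]
where $c,\alpha>0$ depend only on $\G$ and $p$. If $\e>0$, then $h$ is smooth.
\end{theorem}

Second derivatives of $p$-harmonic functions in $\mathbb H^n$ were estimated,
for certain ranges of $p$, in \cite{DM,LPZ}. The proofs of all these results
depend on the step being two; see the open problems in \cite{CCZ}. We know of no
previous case of \eqref{CZ} with $p\ne2$, even in $\mathbb H^1$. Our main result
has no restriction on the step.

\begin{theorem}\label{t:main}
Let $p>3/2$. There is $q_0=q_0(\G,p)>2$ such that \eqref{CZ} holds whenever
\[
\max\Big(1,\frac1{p-1}\Big)<q<q_0 .
\]
In particular, a weak solution of \eqref{eq} has
$\sigma\in HW^{1,2}_{\rm loc}$ if and only if $f\in L^2_{\rm loc}$.
\end{theorem}

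So weak solutions are strong solutions, and $f=0$ almost everywhere on the
critical set $\{\X u=0\}$. For compactly supported $u$, letting $r\to\infty$
gives $\|\X\sigma\|_{L^q(\G)}\le c\|f\|_{L^q(\G)}$.

The condition $p>3/2$ has no Euclidean counterpart, but it cannot be removed.
In $\mathbb H^1$, with $X_1=\partial_1-\frac{x_2}2\partial_3$ and
$X_2=\partial_2+\frac{x_1}2\partial_3$, take the familiar function
$u=x_3+x_1x_2/2$. Then $\X u=(0,x_1)$ and $\sigma=(0,|x_1|^{p-2}x_1)$. Hence $u$
is $p$-harmonic for every $p$, and
\begin{equation}\label{ex}
\X\sigma\in L^q_{\rm loc}\quad\text{if and only if}\quad q(2-p)<1 .
\end{equation}
This example lifts to every group having $\mathbb H^1$ as a graded quotient, for
instance to the free groups and to all groups of rank two or three. In these
groups \eqref{CZ} holds for $q=2$ exactly when $p>3/2$.

For $q>2$, the only other possible obstruction is Euclidean. Consider the
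following Liouville property of $\R^k$.
\begin{itemize}
\item[(E)] Every $p$-harmonic function in $\R^k$ of growth $O(|x|^\kappa)$ is
affine. This is required for some $\kappa>p'=p/(p-1)$ if $p>2$, and for every
$\kappa<2$ if $p\le2$.
\end{itemize}

\begin{theorem}\label{t:allq}
Let $p>3/2$ and assume {\rm(E)}. Then \eqref{CZ} holds for every
$q\in[2,\infty)$ with $q(2-p)<1$.
\end{theorem}

Property (E) is true in the plane. This gives a complete answer for $q\ge2$ in
$\mathbb H^1$, in the Engel group and in every other group of rank two.

\begin{corollary}\label{c:rank2}
Let $k=2$, $1<p<\infty$ and $2\le q<\infty$. Then \eqref{CZ} holds if and only
if $q(2-p)<1$.
\end{corollary}

For $p>2$, property (E) follows from a Euclidean $C^{1,\alpha}$ estimate with
$\alpha>1/(p-1)$. Such an estimate is known in every dimension for $p$ near $2$
\cite{LL}. By \cite{P2} it follows from the $C^{p'}$ conjecture, a proof of
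which has been announced in \cite{P1}. If one grants these two preprints, which
we do not use, then \eqref{CZ} holds in every Carnot group for all $p\ge2$ and
$1<q<\infty$. We do not decide the case $p\le3/2$ in groups without the quotient
$\mathbb H^1$, such as $\mathbb H^n$ with $n\ge2$. Nor do we treat
$q\le1/(p-1)$ when $p<2$.

The Euclidean proof for $q=2$ is an integration by parts, and in a Carnot group
it produces commutators of the same order as the main term. We argue instead on
one scale at a time. Extend $\sigma$ by zero outside its domain. For a fixed
$\gamma>1$, put
\begin{gather*}
\tl{g}_{x,r}=\sup_{R\ge r}\,(r/R)^\gamma\|g\|_{1,B_R(x)},\\
S(x,r)=\frac1r\tl{\sigma}_{x,r},\qquad
E(x,r)=\frac1r\min_{\zeta\in\R^k}\tl{\sigma-\zeta}_{x,r}.
\end{gather*}
Where $E$ is small compared with $S$, the equation is close to a linear one and
singular integrals apply. The heart of the proof is the following packing
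estimate for the remaining balls.

\begin{lemma}\label{l:main}
Let $p,q$ be as in Theorem \ref{t:main} or Theorem \ref{t:allq}. There are
$t\in(1,q)$, $\gamma>1$ and $\beta>0$ such that for all $\e_1,\delta\in(0,1)$
the following holds if $\e>0$ is small enough. Let $u$ solve \eqref{eq} in a
domain containing $B_{1/\e}$, with $S(e,1)\le1$ and $\|f\|_{t,B_R}\le\e$ for
$1\le R\le1/\e$. If $y_1,\dots,y_n\in B_1$ are $\delta$-separated and
$E(y_i,\delta)>\e_1S(y_i,\delta)$ for all $i$, then
\[
\sum_{i=1}^nS(y_i,\delta)^q\,\delta^Q\le c\,\delta^\beta,\qquad
c=c(\G,p,q,\e_1).
\]
\end{lemma}

The lemma rests on a Liouville theorem, proved in Section \ref{s:liou}. It says
that an entire $p$-harmonic function of slow growth does not depend on the
higher layers of $\G$. Blow-up limits therefore live on the step two quotient of
$\G$, where Theorem \ref{t:known} applies. No gradient estimate in higher step
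is needed.

Several tools are borrowed. Differences in central directions go back to Capogna
\cite{Ca} and Domokos \cite{Do}, and the counting of level sets to De Giorgi.
Test functions below the energy exponent come from \cite{BG}, and the splitting
into degenerate and non-degenerate balls is used as in \cite{DuM}. The idea of
deriving second order estimates from compactness and a covering argument is
Caffarelli's \cite{Caf}.

Lemma \ref{l:main} is proved in Section \ref{s:lemma}, and the theorems in
Section \ref{s:thm}. An auxiliary estimate in step two, Lemma \ref{l:two}, is
proved in the Appendix.

\section{Preliminaries}\label{s:pre}

The letter $c$ stands for positive constants that may change at each occurrence.
Unless we say otherwise, they depend only on $\G$ and on the exponents that have
been fixed.

\subsection{Carnot groups}
The Lie algebra of $\G$ is stratified as $V_1\oplus\dots\oplus V_s$, and the
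left invariant fields $X_1,\dots,X_k$ form an orthonormal basis of $V_1$. We
write $\divo Y=\sum X_iY_i$. The identity is $e$, the dilations are $\delta_r$,
and $d$ is the Carnot--Carath\'eodory distance. We put $|x|=d(e,x)$ and
$B_r=B_r(e)$, so that the Haar measure of $B_r(x)$ is $cr^Q$. The horizontal
Sobolev spaces are denoted by $HW^{1,p}$ and $HW^{2,p}$. A function
$\ell$ with constant horizontal gradient is called affine; every vector of
$\R^k$ is the gradient of such a function.

We write $g_B$ for the mean of $g$ on $B$, and
$\mo(g,B)=\|g-g_B\|_{1,B}$. The centered maximal operator is $M$, and
$M_tg=(M|g|^t)^{1/t}$. For almost every $x\in B$ we have \cite{LW}
\begin{equation}\label{rep}
|w(x)-w_B|\le c\int_B|\X w(y)|\,d(x,y)^{1-Q}\,dy ,
\end{equation}
which implies the Poincar\'e inequalities used below.

Let $\G_j=\G/\exp(V_{j+1}\oplus\dots\oplus V_s)$, so that $\G_1=\R^k$. The
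projection $\pi:\G\to\G_j$ maps $B_r$ onto $B_r$, and
$\X(h\circ\pi)=(\X h)\circ\pi$. Integration over the fibers shows that $h$ is
$p$-harmonic if and only if its lift $h\circ\pi$ is.

\subsection{Known results and an auxiliary lemma}
A weak solution of \eqref{eq} satisfies
$\int\langle\sigma,\X\varphi\rangle=-\int f\varphi$ for all
$\varphi\in C_0^\infty$, hence for all bounded $\varphi\in HW^{1,p}_0$. We shall
use that
\begin{equation}\label{mono}
\begin{aligned}
|\A(z)-\A(z')|&\approx(|z|+|z'|)^{p-2}|z-z'|,\\
\langle\A(z)-\A(z'),z-z'\rangle&\approx(|z|+|z'|)^{p-2}|z-z'|^2 .
\end{aligned}
\end{equation}
If $u$ is a solution and $a>0$, then $y\mapsto ar^{-1}u(x\delta_ry)$ is a
solution with stress $a^{p-1}\sigma(x\delta_ry)$ and right hand side
$a^{p-1}rf(x\delta_ry)$. We use this to normalize balls and sizes.

By \cite{CDG}, a $p$-harmonic function $h$ in $B_{2r}$ satisfies
\begin{equation}\label{basic}
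\sup_{B_r}|h|\le c\|h\|_{1,B_{2r}},\qquad
\|\X h\|_{p,B_r}\le cr^{-1}\osc_{B_{2r}}h,
\end{equation}
and an interior H\"older estimate with some positive exponent. Consequently, a
locally bounded sequence of $p$-harmonic functions has a subsequence which
converges, locally uniformly and in $HW^{1,p}_{\rm loc}$, to a $p$-harmonic
function.

Let $\mathcal K$ be the compact set of symmetric matrices with eigenvalues
between $1$ and $p-1$, and let $L_A=\sum A_{ij}X_iX_j$ for $A\in\mathcal K$.
The following facts hold for $1<a<\infty$ by \cite{Fo}. The constants are
uniform in $A$, by the uniform bounds for the fundamental solutions in
\cite{BLU}.
\begin{itemize}
\item[(L1)] The operators $X_iX_jL_A^{-1}$ are bounded on $L^a(\G)$.
\item[(L2)] If $N\in L^a(\G;\R^k)$ has compact support, then there is $U$ with
$L_AU=\divo N$ and $\|\X U\|_{L^a(\G)}\le c\|N\|_{L^a(\G)}$.
\item[(L3)] If $L_AU=0$ in $B_r$, then $U$ is smooth and
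$\sup_{B_{r/2}}|\X\X U|\le cr^{-1}\mo(\X U,B_r)$.
\end{itemize}

We call $F\ge|f|$ a \emph{majorant} of $f$ in a ball $B$ if for every
$A\in\mathcal K$ there is $v_A\in HW^{2,q}(B)$ with $L_Av_A=f$ and
$|\X\X v_A|\le F$ almost everywhere. Majorants rescale in the same way as $f$.

\begin{lemma}\label{l:maj}
Every $f\in L^q(B_2)$ has a majorant $F$ with
$\|F\|_{L^q(B_2)}\le c\|f\|_{L^q(B_2)}$.
\end{lemma}

\begin{proof}
By compactness of $\mathcal K$, it suffices to treat $A=A_0+H$ with $A_0$ fixed
and $|H_{ij}|\le\vartheta$, where $\vartheta$ is small. Extend $f$ by zero, let
$R_{ij}=X_iX_jL_{A_0}^{-1}$, and put
$g=\sum_{n\ge0}(-\sum_{i,j}H_{ij}R_{ij})^nf$. Approximating $g$ by test
functions and using the Poincar\'e inequality, we find $v_A\in HW^{2,q}(B_2)$
with $X_iX_jv_A=R_{ij}g$. Then $L_Av_A=g+\sum H_{ij}R_{ij}g=f$. Moreover,
\[
|\X\X v_A|\le\sum_{n\ge1}\vartheta^{n-1}\sum|R_{i_1j_1}\cdots R_{i_nj_n}f|,
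\]
where the inner sum is over all indices. The right hand side is independent of
$H$, and by (L1) its $L^q$ norm is at most $c\|f\|_{L^q}$ if $\vartheta$ is
small.
\end{proof}

The next lemma is a weighted form of the second order estimates of \cite{Zh}.
Its proof is in the Appendix.

\begin{lemma}\label{l:two}
Let $s=2$. Let $\tau=\frac{p-2}{2(p-1)}$ if $p>2$, and let
$0<\tau<1-\frac1{2(p-1)}$ if $3/2<p\le2$. If $h$ is $p$-harmonic in $B_8$ and
$|h|\le1$, then $\A(\X h)\in HW^{1,2}(B_2)$ and
\[
|\X\A(\X h)|\le|\A(\X h)|^\tau\,\Psi\quad\text{in }B_2,\qquad
\text{where }\|\Psi\|_{L^2(B_2)}\le c .
\]
\end{lemma}

\section{A Liouville theorem}\label{s:liou}

In this section $1<p<\infty$ is arbitrary. Put
$\kappa_p=\max(p,2)/|p-2|\in(1,\infty]$.

\begin{theorem}\label{t:liou}
Let $1\le j\le s$ and $0<\kappa<\min(j+1,\kappa_p)$. If $h$ is $p$-harmonic in
$\G$ and $h(x)=O(|x|^\kappa)$ at infinity, then $h$ is the lift of a
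$p$-harmonic function on $\G_j$.
\end{theorem}

We call $\lambda\in(0,1)$ \emph{admissible} if
$\osc_{B_r}h\le cr^\lambda\osc_{B_1}h$ for all $r<1$ and all $p$-harmonic $h$ in
$B_1$. Some $\lambda$ is admissible by \cite{CDG}. By lifting, an admissible
exponent for $\G$ is admissible for each $\G_j$.

\begin{lemma}\label{l:count}
Let $\lambda$ be admissible, $0<\kappa<\lambda\kappa_p$, $0<\vartheta<1/2$ and
$c_0>0$. Let $h$ be $p$-harmonic in $B_4$ with $|h|\le1$. Let $z\ne e$ be
central with $|z|<1/2$, and put $w(y)=h(yz)-h(y)$ and $T=w(e)$. Suppose that
$T\ge c_0|z|^\kappa$ and that
\begin{equation}\label{thin}
w(y)\le2T,\qquad w(y)+w(yz)\le2(1-\vartheta)T\qquad\text{for }y\in B_2 .
\end{equation}
Then $|z|\ge c(\G,p,\lambda,\kappa,\vartheta,c_0)>0$.
\end{lemma}

\begin{proof}
Let $J$ be an integer to be fixed at the end. Constants may depend on $J$, and
we may assume that $|z|<1/(4J)$. For $0\le i\le J$, put
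\[
T_i=\Big(1-\vartheta+\frac{i\vartheta}{2J}\Big)T,\qquad
\rho_i=2-\frac iJ,\qquad G_i=B_{\rho_i}\cap\{w>T_i\}.
\]
Since $z$ is central, $h_z(y)=h(zy)=h(yz)$ is $p$-harmonic. Both $h$ and $h_z$
are $\lambda$-H\"older continuous in $B_3$, with norms at most $c$. Take
$\varrho=c_1T^{1/\lambda}$ with $c_1$ so small that $\varrho\le1/(4J)$ and that
$w$ oscillates by less than $\vartheta T/(4J)$ on each $B_\varrho(y)$,
$y\in B_2$. Then $B_\varrho\subset G_J$, and so
\begin{equation}\label{low}
|G_J|\ge c|z|^{Q\kappa/\lambda}.
\end{equation}

Fix $i<J$ and let $\phi=\big(w-\frac12(T_i+T_{i+1})\big)^+$. Let $\eta$ be a
Lipschitz cut-off function which equals $1$ on $B'=B_{\rho_{i+1}+1/(4J)}$ and
vanishes outside $B_{\rho_i-1/(4J)}$. Put $P=\{\eta\phi>0\}$ and
$g=|\X h|+|\X h_z|$. Every ball $B_\varrho(y)$ with $y\in P$ lies in $G_i$. Cover
$P$ by such balls, with the balls $B_{\varrho/2}(y)$ disjoint, and apply
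\eqref{basic} on each of them. This gives
\begin{equation}\label{gp}
\int_Pg^p\le c\varrho^{(\lambda-1)p}|G_i|\le cT^{p-p/\lambda}|G_i| .
\end{equation}
Testing the difference of the equations for $h_z$ and $h$ with $\eta^2\phi$, we
get
\[
I:=\int\eta^2g^{p-2}|\X\phi|^2\le c\int_P\eta\,\phi\,g^{p-2}|\X\phi| .
\]
Note that $\phi\le2T$ and $|\X\phi|\le g$ on $P$. If $p\ge2$, it follows that
\[
\int_{B'}|\X\phi|^p\le I\le cT^2\int_Pg^{p-2}.
\]
If $p<2$, then $\eta g^{p-2}|\X\phi|\le(\eta^2g^{p-2}|\X\phi|^2)^{1/p'}$. Hence
$I\le cT^p|G_i|$, and H\"older's inequality gives
\[
\int_{B'}|\X\phi|^p\le I^{p/2}\Big(\int_Pg^p\Big)^{1-p/2}.
\]
In both cases \eqref{gp} yields
\begin{equation}\label{Xphi}
\int_{B'}|\X\phi|^p\le cT^{\,p-p/(\lambda\kappa_p)}|G_i| .
\end{equation}

If $y\in G_{i+1}$, then $\phi(y)\ge cT$, while $\phi(yz)=0$ by \eqref{thin}. We
integrate along the left translates of a geodesic from $e$ to $z$, and use the
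right invariance of the Haar measure, to obtain
\[
T^p|G_{i+1}|\le c\int_{B_{\rho_{i+1}}}|\phi(yz)-\phi(y)|^p\,dy
\le c|z|^p\int_{B'}|\X\phi|^p .
\]
By \eqref{Xphi} and the lower bound for $T$, this gives
$|G_{i+1}|\le c|z|^a|G_i|$ with $a=p(1-\kappa/(\lambda\kappa_p))>0$. Thus
$|G_J|\le c|z|^{Ja}$. Choose $J$ with $Ja>Q\kappa/\lambda$ and compare with
\eqref{low}.
\end{proof}

\begin{lemma}\label{l:center}
Let $\lambda$ be admissible and $0<\kappa<\min(s,\lambda\kappa_p)$. A
$p$-harmonic function $h$ in $\G$ of growth $O(|x|^\kappa)$ is invariant under
$\exp V_s$.
\end{lemma}

\begin{proof}
Suppose not. After a change of sign, $h(x_0z_0)>h(x_0)$ for some $x_0$ and some
$z_0\in\exp V_s$. Choose $\kappa<\kappa_1<\min(s,\lambda\kappa_p)$, and then
$\vartheta\in(0,1/2)$ with
$2^{\kappa_1/s}(1+\vartheta)^\kappa\le2(1-\vartheta)^2$. Let
\[
z_j=z_0^{2^j}=\delta_{2^{j/s}}z_0,\qquad w_j(x)=h(xz_j)-h(x).
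\]
For $R\ge1$, the number
\[
m_R=\sup_{x\in\G,\ j\ge0}2^{-j\kappa_1/s}\,(1+|x|/R)^{-\kappa}\,w_j(x)
\]
is finite, and it is bounded below by a positive constant independent of $R$.
Choose $x$ and $j$ at which at least $(1-\vartheta)m_R$ is attained. Put
$T=w_j(x)$ and $\rho=R+|x|$. With constants independent of $R$, we have
\[
c|z_j|^{\kappa_1}\le T\le c(\rho+|z_j|)^\kappa .
\]
Therefore $|z_j|/\rho\to0$ as $R\to\infty$.

On $B_{\vartheta\rho}(x)$, the definition of $m_R$ gives $w_j\le2T$ and
\[
w_j(y)+w_j(yz_j)=w_{j+1}(y)
\le\frac{2^{\kappa_1/s}(1+\vartheta)^\kappa}{1-\vartheta}\,T
\le2(1-\vartheta)T .
\]
Also $|h|\le c\rho^\kappa$ there, and
$T\rho^{-\kappa}\ge c(|z_j|/\rho)^{\kappa_1}$. We rescale this ball to $B_4$ and
divide $h$ by $c\rho^\kappa$. For large $R$, the result contradicts Lemma
\ref{l:count} with the exponent $\kappa_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:liou}]
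Let $\lambda$ be admissible. Applying Lemma \ref{l:center} in
$\G_s,\dots,\G_{j+1}$, we obtain the conclusion for
$\kappa<\min(j+1,\lambda\kappa_p)$. It remains to show that every $\lambda<1$ is
admissible.

Let $\lambda'<\min(1,\lambda\kappa_p)$. An entire $p$-harmonic function of
growth $O(|x|^{\lambda'})$ is lifted from $\R^k$, so it is constant by the
Euclidean gradient estimate. By compactness, there is $n$ such that every
$p$-harmonic $h$ in $B_{2^n}$ with $\osc_{B_{2^i}}h\le2^{i\lambda'}$ for
$0\le i\le n$ satisfies $\osc_{B_{1/2}}h\le2^{-\lambda'}$. Rescaling and
iterating, we see that $\lambda'$ is admissible. Since $\kappa_p>1$, finitely
many repetitions reach any exponent below $1$.
\end{proof}

\section{Proof of the main lemma, Lemma \ref{l:main}}\label{s:lemma}

From now on $p>3/2$ and $q>\max(1,1/(p-1))$. We fix $b$ and $t$ with
\begin{equation}\label{exps}
\max\Big(1,\frac1{p-1}\Big)<b<t<\min(2,p',q),
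\end{equation}
and we put $l=(p-1)t\in(1,p)$.

\subsection{Estimates below the energy exponent}
For $\xi\in\R^k$, let $\psi(y)=(|\xi|+y)^{p-2}y$, $y>0$. The quotient
$y\psi'/\psi$ lies between $1$ and $p-1$. So, by \eqref{exps}, the function
$\psi(y)^{t-1}/y$ is non-increasing, and it is comparable to the derivative of
$\psi^{t-1}$.

We shall test with $\theta(w)=\operatorname{sign}(w)\psi(|w|)^{t-1}$. This is
justified by first replacing $\psi(|w|)^{t-1}$ with
$\min(\psi(|w|)^{t-1},n|w|,n)$ and then using Fatou's lemma. The set $\{w=0\}$
can be ignored, since $\X w=0$ almost everywhere on it.

\begin{lemma}\label{l:RH}
If $u$ solves \eqref{eq} in $B_{2r}$, then for every $\zeta\in\R^k$
\[
\|\sigma-\zeta\|_{t,B_r}\le c\|\sigma-\zeta\|_{1,B_{2r}}+cr\|f\|_{t,B_{2r}} .
\]
\end{lemma}

\begin{proof}
Let $r=1$ and $\zeta=\A(\xi)$. Put $w=u-\ell$, where $\ell$ is affine with
$\X\ell=\xi$ and $w_{B_2}=0$. By \eqref{mono}, the function $Y=|\sigma-\zeta|$
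is comparable to $\psi(|\X w|)$. Testing with $\eta^{t'}\theta(w)$, where $\eta$
is a cut-off function between $B_1$ and $B_2$, we get
\[
\int\eta^{t'}\psi(|\X w|)|\X w|\,\frac{\psi(|w|)^{t-1}}{|w|}
\le c\int_{B_2}\big(\eta^{t'-1}\psi(|\X w|)+|f|\big)\psi(|w|)^{t-1}.
\]
Where $|\X w|>|w|$, the left integrand is at least $\eta^{t'}\psi(|\X w|)^t$.
Elsewhere $\psi(|\X w|)\le\psi(|w|)$. So Young's inequality gives
\[
\|Y\|_{t,B_1}\le c\|\psi(|w|)\|_{t,B_2}+c\|f\|_{t,B_2}.
\]

Choose $t_0\in(b,t)$ with $t/t_0<Q/(Q-1)$. The function $\psi^{t_0}$ is doubling
and comparable to a convex function. By \eqref{rep} and Jensen's inequality,
\[
\psi(|w(x)|)^{t_0}\le c\int_{B_2}Y(y)^{t_0}d(x,y)^{1-Q}\,dy .
\]
Minkowski's inequality then gives $\|\psi(|w|)\|_{t,B_2}\le c\|Y\|_{t_0,B_2}$.
By scaling and interpolation, for every $\vartheta>0$ and every ball $B$ with
$2B\subset B_2$,
\[
\|Y\|_{t,B}\le\vartheta\|Y\|_{t,2B}+c(\vartheta)\|Y\|_{1,2B}+c\|f\|_{t,2B}.
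\]
Let $\Phi$ be the supremum of $|B|\,\|Y\|_{t,B}$ over the balls with
$4B\subset B_2$. It is finite, as $Y\in L^{p'}$. Covering $2B$ by balls of half
the radius of $B$, we obtain
\[
\Phi\le c\vartheta\Phi+c(\vartheta)\big(\|Y\|_{1,B_2}+\|f\|_{t,B_2}\big).
\]
The lemma follows on taking $\vartheta$ small.
\end{proof}

\begin{lemma}\label{l:comp}
Let $\gamma,\eta>0$ and $R_0\ge1$. There is $\e>0$ with the following property.
If $u$ solves \eqref{eq} in $B_{1/\e}$ and
\[
\|\sigma\|_{1,B_R}\le R^\gamma,\qquad\|f\|_{t,B_R}\le\e\qquad
\text{for }1\le R\le1/\e,
\]
then there is a $p$-harmonic function $h$ in $\G$ such that
\[
|h(x)|\le c(1+|x|)^{1+\frac\gamma{p-1}},\qquad
\int_{B_{R_0}}|\sigma-\A(\X h)|\le\eta .
\]
The constant $c$ does not depend on $\eta$ or $R_0$.
\end{lemma}

\begin{proof}
We begin with a comparison estimate. Let $v$ be $p$-harmonic in $B_1$ with
$w=u-v\in HW^{1,p}_0(B_1)$, and put
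$\mathcal E=\langle\sigma-\A(\X v),\X w\rangle$. Testing with $\theta(w)$ for
$\xi=0$ gives
\[
\int\mathcal E\,|w|^{l-p}\le c\int|f|\,|w|^{l-p+1}.
\]
Where $|\X w|>\vartheta|\X u|$, we have $\mathcal E\ge c(\vartheta)|\X w|^p$ by
\eqref{mono}. Since $l<p$, it follows that
\[
|\X w|^l\le\vartheta^l|\X u|^l+\vartheta^l|w|^l+c(\vartheta)\,\mathcal E\,|w|^{l-p}.
\]
By the inequalities of Young and Poincar\'e, for all small $\vartheta$,
\begin{equation}\label{compar}
\int_{B_1}|\X u-\X v|^l\le c\vartheta^l\int_{B_1}|\X u|^l
+c(\vartheta)\int_{B_1}|f|^t .
\end{equation}

Now let $u_j$ satisfy the hypotheses with $\e_j\to0$. It suffices to find a
subsequence whose stresses converge in $L^1_{\rm loc}$ to $\A(\X h)$, with $h$
as in the statement. Put $\mu=\gamma/(p-1)$ and fix $R\ge1$. For large $j$,
Lemma \ref{l:RH} gives $\|\X u_j\|_{l,B_{4R}}\le cR^\mu$. Let $v_j$ be the
$p$-harmonic function in $B_{4R}$ with the boundary values of $u_j$. By
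\eqref{compar}, $\X u_j-\X v_j\to0$ in $L^l(B_{4R})$. By the Poincar\'e
inequality and \eqref{basic}, $\osc_{B_{2R}}v_j\le cR^{1+\mu}$ for large $j$.

So a subsequence of $\X u_j$ converges in $L^l(B_R)$ to the gradient of a
$p$-harmonic function whose oscillation on $B_R$ is at most $cR^{1+\mu}$. A
diagonal argument produces $h$. Finally, $\A$ is continuous from $L^l$ to $L^t$.
\end{proof}

\subsection{Balls on which the stress is nearly constant}

\begin{lemma}\label{l:flat}
There is $\e_0>0$ with the following property. Let $u$ solve \eqref{eq} in
$B_r$, and let $F$ be a majorant of $f$. Let $0<\rho\le r$ and $\zeta_*\ne0$,
and suppose that
\[
\Lambda:=\frac1r\|\sigma-\zeta_*\|_{1,B_r}+\sup_{\rho\le R\le r}\|F\|_{t,B_R}
\le\e_0\frac{|\zeta_*|}r .
\]
Then there is $\zeta\in\R^k$ with $\|\sigma-\zeta\|_{1,B_R}\le c\Lambda R$ for
$\rho\le R\le r$.
\end{lemma}

\begin{proof}
We normalize $r=|\zeta_*|=1$ and write $B^i=B_{2^{-i}}$. It suffices to show
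that, for a constant $K\ge1$,
\begin{equation}\label{ind}
\mo(\sigma,B^j)\le K\Lambda2^{-j}\qquad\text{whenever }2^{-j}\ge\rho .
\end{equation}
For $j\le2$ this is clear if $K$ is large. Let $j\ge3$, and assume \eqref{ind}
for all smaller indices. The constants $c$ below do not depend on $K$.

Put $\zeta=\sigma_{B^{j-1}}=\A(\xi)$. Summing \eqref{ind}, we get
$|\zeta-\zeta_*|\le cK\Lambda\le1/2$ if $\e_0$ is small. Together with Lemma
\ref{l:RH}, we also get $\|\sigma-\zeta\|_{t,B^i}\le cK\Lambda2^{-i}$ for
$1\le i\le j$. Write $D\A(\xi)=|\xi|^{p-2}A$ with $A\in\mathcal K$, and
\begin{equation}\label{N}
\sigma-\zeta=|\xi|^{p-2}A(\X u-\xi)+N .
\end{equation}
If $|\sigma-\zeta|\le1/4$, then $|N|\le c|\sigma-\zeta|^2$. Otherwise
$|N|\le c|\sigma-\zeta|^{\max(1,1/(p-1))}$. Thus $|N|\le c|\sigma-\zeta|^b$
everywhere. With $a=t/b>1$ and $\Gamma=(K\Lambda)^b$, we obtain
\begin{equation}\label{Nest}
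\|N\|_{a,B^i}\le c\,\Gamma\,2^{-ib},\qquad1\le i\le j .
\end{equation}

Let $N_i$ be the restriction of $N$ to $B^i\setminus B^{i+1}$ for $1\le i<j$,
and let $N_j$ be its restriction to $B^j$. Solve $L_AU_i=\divo N_i$ by (L2), and
put
\[
U=|\xi|^{p-2}u-v_A+\sum_{i=1}^jU_i .
\]
By \eqref{eq} and \eqref{N}, $L_AU=0$ in $B^1$. We estimate the pieces in turn.

The Poincar\'e inequality gives $\mo(\X v_A,B^i)\le c\Lambda2^{-i}$ for
$i\le j$. By (L2) and \eqref{Nest},
$\sum_i\|\X U_i\|_{1,B^1}\le c\Gamma$. By \eqref{N},
$\mo(\X u,B^1)\le c(\Lambda+\Gamma)$. Hence
$\mo(\X U,B^1)\le c(\Lambda+\Gamma)$, and (L3) yields
\[
\mo(\X U,B^j)\le c(\Lambda+\Gamma)2^{-j}.
\]
If $i\le j-2$, then $L_AU_i=0$ in $B^{i+1}$. So (L3), (L2) and \eqref{Nest} give
\[
\mo(\X U_i,B^j)\le c\,2^{i-j}\|\X U_i\|_{a,B^{i+1}}
\le c\,\Gamma\,2^{-j}2^{-i(b-1)} .
\]
For $i=j-1$ and $i=j$, the same bound follows directly from (L2).

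We add these estimates, using $b>1$, and return to $\sigma$ by \eqref{N} and
\eqref{Nest}. The result is
\[
\mo(\sigma,B^j)\le c_1\big(\Lambda+(K\Lambda)^b\big)2^{-j}.
\]
This proves \eqref{ind} if $K\ge2c_1$ and $K^b\e_0^{b-1}\le1$.
\end{proof}

The next lemma is needed only for Theorem \ref{t:allq}.

\begin{lemma}\label{l:hold}
Let $3/2<p\le2$ and $0<\alpha<p-1$, and assume {\rm(E)}. If $u$ is $p$-harmonic
in $B_8$ and $|u|\le1$, then $[\sigma]_{C^\alpha(B_2)}\le c$.
\end{lemma}

\begin{proof}
Fix $x\in B_3$, and put
$m(r)=\sup_{r\le R\le1}(r/R)^\alpha\|\sigma\|_{1,B_R(x)}$. We apply Lemma
\ref{l:comp} with $\gamma=\alpha$. The function $h$ that it provides has growth
exponent less than $2$, so it is affine by Theorem \ref{t:liou} and (E). Hence,
given $\eta>0$, there is $r_0>0$ such that for each $r\le r_0$
\[
\|\sigma-\zeta_*\|_{1,B_r(x)}\le\eta\,m(r)\qquad\text{for some }\zeta_*\in\R^k .
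\]

If $\|\sigma\|_{1,B_r(x)}\le2^{-Q-1}m(r)$, then $m(r/2)=2^{-\alpha}m(r)$.
Otherwise, if $\eta$ was chosen small enough, Lemma \ref{l:flat} applies with
$F=0$. It gives $\mo(\sigma,B_\rho(x))\le c(\rho/r)m(r)$ for all $\rho\le r$.
Let $r$ run through $r_0,r_0/2,\dots$ until the second case occurs, if it ever
does. We obtain $\mo(\sigma,B_\rho(x))\le c\rho^\alpha$ for all $\rho\le r_0$,
and Campanato's criterion applies.
\end{proof}

\subsection{The packing estimate}
For $p>3/2$ we have $p'<\min(3,\kappa_p)$. So we can fix $\gamma>1$ with
\begin{equation}\label{gamma}
\kappa:=1+\frac\gamma{p-1}<\min(3,\kappa_p).
\end{equation}
By Theorem \ref{t:liou}, the function $h$ of Lemma \ref{l:comp} is then lifted
from $\G_2$. Write $\bar\sigma=\A(\X h)$. By Theorem \ref{t:known} and Lemma
\ref{l:two}, there are $\alpha\in(0,1]$ and $\tau>0$, depending only on $\G$ and
$p$, such that
\begin{gather}
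\|\bar\sigma\|_{C^\alpha(B_R)}\le c(R)\quad\text{for every }R,\label{hbar}\\
|\X\bar\sigma|\le|\bar\sigma|^\tau\Psi\quad\text{in }B_2,\qquad
\|\Psi\|_{L^2(B_2)}\le c .\label{wbar}
\end{gather}
We extend $\Psi$ by zero.

\begin{proof}[Proof of Lemma \ref{l:main}]
Take $h$ from Lemma \ref{l:comp} with
$\int_{B_2}|\sigma-\bar\sigma|\le\delta^{Q+\gamma}$. Let $y$ be one of the
points $y_i$, and put $\zeta=\bar\sigma_{B_\delta(y)}$. Since $S(e,1)\le1$ and
$|\zeta|\le c$, the radii $R\ge1$ contribute at most $c\delta^\gamma$ to
$\tl{\sigma-\zeta}_{y,\delta}$. Therefore
\begin{equation}\label{tail}
\tl{\sigma-\zeta}_{y,\delta}\le
\sup_{\delta\le R\le1}(\delta/R)^\gamma\|\bar\sigma-\zeta\|_{1,B_R(y)}
+c\delta^\gamma .
\end{equation}
The hypothesis on $y$ gives
\begin{equation}\label{nonflat}
\delta S(y,\delta)\le\e_1^{-1}\tl{\sigma-\zeta}_{y,\delta}.
\end{equation}
By \eqref{hbar}, the right hand side of \eqref{tail} is at most
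$c\delta^\alpha$. Hence
\begin{equation}\label{S1}
S(y,\delta)\le c\delta^{\alpha-1},\qquad
|\zeta|\le\delta S(y,\delta)+\tl{\sigma-\zeta}_{y,\delta}\le c\delta^\alpha .
\end{equation}

It follows that $|\bar\sigma|\le cR^\alpha$ on $B_R(y)$ for $\delta\le R\le1$.
We apply the Poincar\'e inequality and \eqref{wbar} on the dyadic balls between
$B_\delta(y)$ and $B_R(y)$, and obtain
\[
\|\bar\sigma-\zeta\|_{1,B_R(y)}\le cR^{1+\alpha\tau}\inf_{B_{\delta/2}(y)}M\Psi .
\]
Put $\beta_0=\min(\alpha\tau,\gamma-1)$. Then \eqref{tail} and \eqref{nonflat}
give
\[
S(y,\delta)\le c\delta^{\beta_0}\inf_{B_{\delta/2}(y)}(1+M\Psi).
\]
The balls $B_{\delta/2}(y_i)$ are disjoint. So the maximal theorem yields
\[
\sum_iS(y_i,\delta)^2\delta^Q\le c\delta^{2\beta_0}.
\]
For $q\le2$, H\"older's inequality proves the lemma with $\beta=q\beta_0$. For
$q>2$, we use \eqref{S1} and get the estimate with
\begin{equation}\label{beta}
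\beta=2\beta_0-(q-2)(1-\alpha).
\end{equation}
This is positive for $q<q_0:=2+2\beta_0$, which settles the range of Theorem
\ref{t:main}.

Now assume (E). If $p>2$, we choose $\gamma$ so close to $1$ that $\kappa<2$ and
that (E) applies to $\kappa$. Then $h$ is affine by Theorem \ref{t:liou}. So
\eqref{tail} and \eqref{nonflat} give $S(y,\delta)\le c\delta^{\gamma-1}$, and
the lemma holds for every $q$ with $\beta=q(\gamma-1)$.

If $3/2<p\le2$, we may take $\alpha$ close to $p-1$ by Lemma \ref{l:hold}, and
$\tau$ close to $1-\frac1{2(p-1)}$ by Lemma \ref{l:two}. Since $\kappa_p>3$, we
may also take $\gamma$ close to $2(p-1)$. Then $\beta_0$ is close to $p-3/2$,
and the exponent \eqref{beta} is close to $1-q(2-p)>0$.
\end{proof}

\section{Sobolev regularity of the stress}\label{s:thm}

We prove Theorems \ref{t:main} and \ref{t:allq} together. By scaling, we may
assume that $u$ solves \eqref{eq} in $B_2$ and that $\sigma\not\equiv0$. Let $F$
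be the majorant from Lemma \ref{l:maj}, extended by zero, and put
\[
D(x,r)=\sup_{R\ge r}\|F\|_{t,B_R(x)}\le M_tF(x).
\]
Under a rescaling, $S$, $E$ and $D$ are multiplied by the same factor. If
$d(x,y)\le Lr$ and $1/L\le r'/r\le L$, then
\begin{equation}\label{move}
S(y,r')\le c(L)S(x,r),
\end{equation}
and the same holds for $E$ and $D$. We call a pair $(x,r)$ \emph{flat} if
$E(x,r)\le\e_1S(x,r)$, and \emph{quiet} if $D(x,r)\le\e S(x,r)$. The constants
are chosen in the order $\e_1$, $\delta$, $\e$.

\subsection{Flat pairs and starting pairs}

\begin{lemma}\label{l:persist}
Let $\e_1$ be small enough. Let $(x,r)$ be flat with $B_r(x)\subset B_2$, let
$0<\rho\le r$, and suppose that $\|F\|_{t,B_R(x)}\le\e_1S(x,r)$ for
$\rho\le R\le r$. Then
\[
E(x,\rho)\le c\,\e_1S(x,r)\le c_2\,\e_1\frac\rho r\,S(x,\rho).
\]
\end{lemma}

\begin{proof}
Normalize $r=S(x,r)=1$, and let $\zeta_*$ attain the minimum in $E(x,1)$. Then
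$|\zeta_*|\ge1-\e_1$, so Lemma \ref{l:flat} applies with $\Lambda\le2\e_1$. The
vector $\zeta$ that it provides satisfies $|\zeta-\zeta_*|\le c\e_1$. Hence
$\|\sigma-\zeta\|_{1,B_R(x)}$ is at most $c\e_1R$ for $\rho\le R\le1$, and at
most $c\e_1R^\gamma$ for $R\ge1$. Since $\gamma>1$, we get
$\tl{\sigma-\zeta}_{x,\rho}\le c\e_1\rho$. This is the first inequality. The
second follows from $\rho S(x,\rho)\ge|\zeta|-c\e_1\rho\ge1/2$.
\end{proof}

We now fix $\e_1$. Next we fix $\delta\le\min(1/2,1/c_2)$ so small that the
bound $c\delta^\beta$ in Lemma \ref{l:main} is at most $1/2$. From here on,
constants may depend on $\delta$.

We call $(x,r)$ a \emph{starting pair} if it is quiet and not flat, while
$(x,r/\delta)$ is not quiet. Lemma \ref{l:main} does not control these pairs.
The next lemma will show that they are sparse.

\begin{lemma}\label{l:hole}
There is $\delta_1\in(0,1)$ such that the following holds for every small enough
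$\e$. If $(x,r)$ is a starting pair with $x\in B_1$ and $r\le\delta\e$, then
there is a set $H(x,r)\subset B_{2r/\delta}(x)$ with $|H(x,r)|\ge cr^Q$ such
that, for each $y\in H(x,r)$,
\begin{itemize}
\item[(i)] $(y,\delta_1r)$ is flat, and
$\|F\|_{t,B_R(y)}\le\e_1S(y,\delta_1r)$ for all $R\le\delta_1r$;
\item[(ii)] $S(x,r)\le c\,\e^{-1}M_tF(y)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{move}, every $y\in B_{2r/\delta}(x)$ satisfies
\[
S(x,r)\le cS(x,r/\delta)\le c\,\e^{-1}D(x,r/\delta)\le c\,\e^{-1}M_tF(y).
\]
This is (ii).

To prove (i), normalize $x=e$ and $r=S(x,r)=1$. We have
\[
S(e,1/\delta)<\e^{-1}D(e,1/\delta)\le\e^{-1}D(e,1)\le1 .
\]
So the radii $R\ge1/\delta$ contribute less than $\delta^{\gamma-1}$ to the
supremum $S(e,1)=1$. It follows that
$\|\sigma\|_{1,B_{1/\delta}}\ge\delta^Q$.

Take $h$ from Lemma \ref{l:comp} with
$\int_{B_{3/\delta}}|\sigma-\bar\sigma|\le\delta_1^{Q+\gamma}$. If $\delta_1$ is
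small, there is $y_0\in B_{1/\delta}$ such that $\zeta=\bar\sigma(y_0)$ has
$|\zeta|\ge\delta^Q/2$. As in \eqref{tail}, estimate \eqref{hbar} gives
\[
\tl{\sigma-\zeta}_{y,\delta_1}\le c\,\delta_1^\alpha\qquad
\text{for }y\in B_{\delta_1}(y_0).
\]
We fix $\delta_1$ so small that all these pairs $(y,\delta_1)$ are flat and have
$S(y,\delta_1)\ge1$.

Finally, $\int_{B_{3/\delta}}F^t\le c\,\e^t$. By the weak type estimate for $M$,
if $\e$ is small then $M_t(F1_{B_{3/\delta}})\le\e_1$ on at least half of
$B_{\delta_1}(y_0)$. We take this set as $H(x,r)$.
\end{proof}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:allq}}
Fix $\e\le\min(\delta^Q\e_1,1/4)$ so small that Lemmas \ref{l:main} and
\ref{l:hole} apply. For $j\ge0$, put $r_j=\e\delta^j$ and
\[
P_j=\{x\in B_1:(x,r_j)\text{ is quiet and not flat}\}.
\]
Let $a_j$ be the supremum of $\sum_iS(x_i,r_j)^qr_j^Q$ over the $r_j$-separated
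subsets $\{x_i\}$ of $P_j$. For $j\ge1$, define $b_j$ in the same way, using
only those $x_i$ for which $(x_i,r_j)$ is a starting pair. These numbers are
finite, and $a_0\le c\|\sigma\|_{L^1(B_2)}^q$.

\emph{Step 1. We have $a_{j+1}\le\frac12a_j+b_{j+1}$.}

Suppose that $x\in P_{j+1}$ and that $(x,r_j)$ is quiet. For
$r_{j+1}\le R\le r_j$, we then have
\[
\|F\|_{t,B_R(x)}\le\delta^{-Q}D(x,r_j)\le\e_1S(x,r_j).
\]
If $(x,r_j)$ were flat, Lemma \ref{l:persist} would make $(x,r_{j+1})$ flat.
Hence $x\in P_j$. So every point of $P_{j+1}$ either lies in $P_j$ or gives a
starting pair.

Let $\{x_{j,i}\}_i$ be a maximal $r_j$-separated subset of $P_j$. The balls
$B_{r_j}(x_{j,i})$ cover $P_j$. We rescale each of them to $B_1$, normalize
$S=1$, and apply Lemma \ref{l:main}. The points of an $r_{j+1}$-separated subset
of $P_{j+1}$ that lie in $B_{r_j}(x_{j,i})$ contribute at most
$\frac12S(x_{j,i},r_j)^qr_j^Q$. Summing over $i$ proves the claim.

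\emph{Step 2. We have $\sum_{j\ge1}b_j\le c\|f\|_{L^q(B_2)}^q$.}

For each $j\ge1$, take any family of starting pairs $(x,r_j)$ whose centers are
$r_j$-separated points of $B_1$. We claim that all the sets $H(x,r_j)$ together
have bounded overlap. For a fixed $j$ this is clear.

Suppose that $y\in H(x,r_j)\cap H(x',r_{j'})$ with $r_{j'}\le\delta_1r_j$. By
Lemma \ref{l:hole}(i) and Lemma \ref{l:persist},
\[
E(y,r_{j'})\le c\,\delta^{j'-j}S(y,r_{j'}).
\]
By \eqref{move}, the same inequality holds with $x'$ in place of $y$ and a
larger constant. Since $(x',r_{j'})$ is not flat, we must have $j'-j\le c$. This
proves the claim.

Now Lemma \ref{l:hole}(ii), the maximal theorem and Lemma \ref{l:maj} give
\[
\sum S(x,r_j)^qr_j^Q\le c\sum\int_{H(x,r_j)}(M_tF)^q
\le c\int_{\G}(M_tF)^q\le c\|f\|_{L^q(B_2)}^q .
\]
Here we used that $t<q$.

\emph{Step 3. Conclusion.}

Define $\Theta\ge0$ by
\[
\Theta^q=\sum_{j,i}S(x_{j,i},r_j)^q\,1_{B_{r_j}(x_{j,i})}.
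\]
By Steps 1 and 2,
\begin{equation}\label{Theta}
\int\Theta^q\le c\sum_ja_j
\le c\big(\|\sigma\|_{L^1(B_2)}^q+\|f\|_{L^q(B_2)}^q\big).
\end{equation}
By \eqref{move}, $S(x,r_j)\le c\,\Theta(x)$ whenever $x\in P_j$.

Fix $x\in B_1$. Let $j_*\le\infty$ be the first index $j$ such that $(x,r_j)$ is
flat and $M_tF(x)\le\e S(x,r_j)$. If $j<j_*$, then either
$S(x,r_j)<\e^{-1}M_tF(x)$ or $x\in P_j$. Using \eqref{move} at the index $j_*$,
we get
\[
E(x,r_j)\le S(x,r_j)\le c\big(\Theta(x)+M_tF(x)+\|\sigma\|_{L^1(B_2)}\big)
\qquad\text{for }j\le j_* .
\]
For $j>j_*$, Lemma \ref{l:persist} gives $E(x,r_j)\le cS(x,r_{j_*})$. Thus
\begin{equation}\label{point}
\sup_jE(x,r_j)\le c\big(\Theta(x)+M_tF(x)+\|\sigma\|_{L^1(B_2)}\big).
\end{equation}

Let $\varphi_j$ be a standard mollifier supported in $B_{r_j}$, and put
\[
\sigma_j(x)=\int\sigma(y)\varphi_j(y^{-1}x)\,dy .
\]
Since $\X\varphi_j$ has mean zero, $|\X\sigma_j(x)|\le cE(x,r_j)$. By
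\eqref{Theta} and \eqref{point},
\[
\|\X\sigma_j\|_{L^q(B_1)}\le c\big(\|f\|_{L^q(B_2)}+\|\sigma\|_{L^1(B_2)}\big).
\]
Letting $j\to\infty$ and using the Poincar\'e inequality, we conclude that
$\sigma\in HW^{1,q}(B_1)$ and that \eqref{CZ} holds. \qed

\subsection{Proof of Corollary \ref{c:rank2}}
If $k=2$, then $\G_2=\mathbb H^1$. So the condition $q(2-p)<1$ is necessary by
\eqref{ex}. For $q\ge2$ this condition forces $p>3/2$. By Theorem \ref{t:allq},
it only remains to verify (E) in the plane.

For $p>2$, there is $\alpha>1/(p-1)$ such that planar $p$-harmonic functions
satisfy $[\nabla h]_{C^\alpha(B_{1/2})}\le c\sup_{B_1}|h|$; see \cite{ATU}. By
scaling, this gives (E). The case $p=2$ is classical.

Let $p<2$, and let $h$ be $p$-harmonic in $\R^2$ of growth $O(|x|^\kappa)$ with
$1<\kappa<2$. Then $\nabla h=O(|x|^{\kappa-1})$. The conjugate function
$\tilde h$, whose gradient is the rotation of $\A(\nabla h)$ by a right angle,
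is $p'$-harmonic. Its growth exponent is $1+(\kappa-1)(p-1)<p=(p')'$. Since
$p'>2$, the previous case shows that $\tilde h$ is affine, and hence so is $h$.
\qed

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{l:two}]
Put $m=p-2$ and $\nu=2(p-1)(1-\tau)-2$. Then $\nu=m$ if $p>2$, and
$-1<\nu<2m\le m$ if $p\le2$. In both cases
\begin{equation}\label{nu}
-1<\nu\le m,\qquad m(\nu-m)\ge0,\qquad 2\nu+2-m\ge0 .
\end{equation}
It suffices to bound $W=|\X h|^{\nu/2}\X h$ in $HW^{1,2}(B_2)$. Indeed,
$\A(\X h)=|W|^{\tau/(1-\tau)}W$, so the chain rule gives the lemma with
$\Psi=c|\X W|$.

For $0<\e<1$, let $v$ minimize $\int_{B_6}(\e+|\X v|^2)^{p/2}$ subject to
$v-h\in HW^{1,p}_0(B_6)$. By uniform convexity, $\X v\to\X h$ in $L^p(B_6)$ as
$\e\to0$. By Theorem \ref{t:known}, $v$ is smooth, and
$\omega=(\e+|\X v|^2)^{1/2}\le c$ in $B_3$. Write
\[
V=\X v,\quad Y=\omega^mV,\quad H_{ij}=X_iX_jv,\quad n=V/\omega,\quad
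a=Hn,\quad a'=H^Tn .
\]
Thus $\X\omega=a$ and $|a|\le|H|$. The fields $Z_{ij}=[X_i,X_j]$ are central,
and $Z_{ij}v=H_{ij}-H_{ji}$. We write $Zv$ for the matrix $(Z_{ij}v)$. Let
$\eta$ be a cut-off function between $B_2$ and $B_3$, and put
\[
I=\int\eta^2\omega^\nu|H|^2,\qquad
\mathcal R=\int\omega^{\nu+1}\big(\eta|\X\eta||H|+\eta^2|\X Zv|\big).
\]
Repeated indices are summed below.

The equation $X_iY_i=0$ gives $X_iX_jY_i=Z_{ij}Y_i$, and
$|Z_{ij}Y_i|\le c\omega^m|\X Zv|$. We multiply by $\eta^2\omega^{\nu-m}V_j$ and
integrate by parts. Since
\[
X_jY_i=\omega^m(H_{ji}+ma_jn_i),\qquad
X_i(\omega^{\nu-m}V_j)=\omega^{\nu-m}\big(H_{ij}+(\nu-m)a_in_j\big),
\]
we obtain
\begin{equation}\label{A1}
\int\eta^2\omega^\nu\big(\operatorname{tr}H^2+\nu\langle a,a'\rangle
+m(\nu-m)\langle a,n\rangle^2\big)\le c\mathcal R .
\end{equation}
Next we integrate by parts in $\int\eta^2(Z_{ij}v)X_i(\omega^\nu V_j)$, and get
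\begin{equation}\label{A2}
\int\eta^2\omega^\nu\big(|H|^2-\operatorname{tr}H^2+\nu|a|^2
-\nu\langle a,a'\rangle\big)\le c\mathcal R .
\end{equation}
Adding \eqref{A1} and \eqref{A2} and using \eqref{nu}, we find that
$\min(1,1+\nu)\,I\le c\mathcal R$.

It remains to bound $\mathcal R$. Each $Z_{ij}v$ solves the linearized equation.
Testing that equation with $\eta^4Z_{ij}v$ gives
\[
\int\eta^4\omega^m|\X Zv|^2\le c\int\eta^2\omega^m|Zv|^2\le cI,
\]
because $\omega^m\le c\,\omega^\nu$. The powers $\omega^{\nu+2}$ and
$\omega^{2\nu+2-m}$ are bounded in $B_3$, by \eqref{nu}. So the Cauchy--Schwarz
inequality yields $\mathcal R\le cI^{1/2}$, and therefore $I\le c$.

Thus $\omega^{\nu/2}V$ is bounded in $HW^{1,2}(B_2)$, uniformly in $\e$. Letting
$\e\to0$ gives the required bound for $W$.
\end{proof}

\end{document}
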